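\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\mathrm k}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\h}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cc}{C^\infty_0}
\newcommand{\git}{/\!\!/}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
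\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}[prp]{Lemma}

\begin{document}

\title[The Gelfand--Kazhdan criterion for tempered pairs]
{Removable singularities and the Gelfand--Kazhdan criterion for tempered pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a non-archimedean local field of characteristic zero, we show that
the Gelfand--Kazhdan criterion for a tempered pair with reductive
subgroup needs to be checked only away from a subvariety, which is
subject to an explicit condition on cocharacters. This follows from a
removable singularity theorem for equivariant distributions on smooth
affine varieties with a reductive group action. No classification of
pairs or of nilpotent orbits is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $\rk$ be a non-archimedean local field of characteristic zero, with
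ring of integers $\cO$, uniformizer $\varpi$ and $|\varpi|=q^{-1}$,
where $q$ is the order of the residue field. Varieties, groups and
cocharacters are defined over $\rk$. A bold letter denotes a variety,
and the same plain letter denotes its set of $\rk$-points. Reductive
groups may be disconnected. If a cocharacter $\lambda$ acts on a
finite dimensional space $V$, with weight spaces $V_n$, put
\[
   \rho_V(\lambda):=\sum_{n>0} n\,\dim V_n .
\]

Let $\bJ$ be a linear algebraic group such that $J$ is unimodular, for
example a reductive group or a Jacobi group. Let $\bS$ be a reductive
subgroup, and write $\mathfrak j$ and $\mathfrak s$ for the Lie
algebras. For a cocharacter $\lambda$ of $\bS$, put
\[
   \delta(\lambda):=\rho_{\mathfrak j}(\lambda)-2\rho_{\mathfrak s}(\lambda).
\]
We call $(\bJ,\bS)$ \emph{tempered} if $\delta(\lambda)\geq 0$ for all
$\lambda$. For real reductive groups this is the criterion of Benoist
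and Kobayashi \cite{BK15} for $L^2(J/S)$ to be tempered. A
\emph{critical subvariety} of $\bJ$ is a connected component,
containing a $\rk$-point, of
\[
   \{j\in \bJ\mid j\lambda_2 j^{-1}=\lambda_1\},
\]
where $\lambda_1,\lambda_2$ are cocharacters of $\bS$ (possibly trivial)
with $\delta(\lambda_1)=\delta(\lambda_2)=0$.

\medskip

Our main result says that most of the double cosets which are usually
troublesome in a multiplicity one problem can be ignored.

\begin{introtheorem}\label{A}
Assume that $(\bJ,\bS)$ is tempered. Let $\bZ\subset \bJ$ be the common
zero locus of finitely many bi-$\bS$-invariant regular functions, and
assume that $\bZ$ contains no critical subvariety. Let $\sigma$ be a
continuous involutive anti-automorphism of $J$ such that $\sigma(S)=S$
and
\[
   \sigma(j)\in SjS\qquad\textrm{for all } j\in J\setminus Z .
\]
Then every bi-$S$-invariant distribution on $J$ is $\sigma$-invariant.
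Consequently, every irreducible admissible smooth representation $\pi$
of $J$ satisfies
\[
   \dim\Hom_S(\pi,\C)\cdot\dim\Hom_S(\pi^\vee,\C)\leq 1 .
\]
\end{introtheorem}

Suppose that $\bJ$ is connected and that $\bS\,\mathbf C\,\bS$ is
Zariski dense for every critical subvariety $\mathbf C$. Then the zero
locus of \emph{any} non-zero bi-invariant function may serve as $\bZ$,
so that only generic double cosets have to be examined. This applies
when $\delta(\lambda)>0$ for all $\lambda\neq 0$. It also applies in
borderline cases where generic stabilizers are non-compact tori, such
as the equal rank theta correspondences. For other tempered pairs the
theorem names the additional subvarieties whose generic points must be
examined.

Theorem \ref{A} comes from a statement about arbitrary actions. Let a
reductive group $\bH$, with Lie algebra $\h$, act on a smooth affine
variety $\bY$, and let $\chi:H\to\C^\times$ be a smooth character. The
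group $H$ acts on the space $\Cc(Y)$ of locally constant, compactly
supported functions by $(h\cdot f)(y):=f(h^{-1}y)$. A distribution
$\xi$, that is, a linear functional on $\Cc(Y)$, is called
\emph{equivariant} if $\xi(h\cdot f)=\chi(h)\xi(f)$. When a cocharacter
$\lambda$ of $\bH$ fixes a point $y\in Y$, put
\[
   \Delta(\lambda,y):=\rho_{T_yY}(\lambda)-\rho_\h(\lambda)
        +\log_q|\chi(\lambda(\varpi))| .
\]
Let $\bZ\subset\bY$ be the common zero locus of finitely many
$\bH$-invariant regular functions. We call $\bZ$ \emph{removable} if,
for every $y\in Z$ and every cocharacter $\lambda$ fixing $y$,
\begin{itemize}
\item[(R1)] $\Delta(\lambda,y)\geq 0$, and
\item[(R2)] if $\Delta(\lambda,y)=0$, then the connected component
through $y$ of the fixed locus $\bY^\lambda$ is not contained in $\bZ$.
\end{itemize}

\begin{introtheorem}\label{B}
If $\bZ$ is removable, then the equivariant distributions whose support
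is disjoint from $Z$ are weakly dense in the space of all equivariant
distributions on $Y$. If moreover all $H$-orbits in $Y\setminus Z$ are
closed in $Y$, then the equivariant measures on these orbits span a
weakly dense subspace.
\end{introtheorem}

Neither (R1) nor (R2) can be omitted; see Section \ref{sharp}. Here are
two families to which Theorem \ref{B} applies.

\begin{introcorollary}\label{C}
{\rm (a)} Let $\bH$ be connected and $\chi$ unitary. Let $\bX$ be a
connected smooth affine $\bH$-variety with an invariant, nowhere
vanishing top form. Let $\bY$ be $\bH\times\bX$ or $\h\times\bX$, with
the adjoint action on the first factor. Then the zero locus of every
non-zero invariant regular function on $\bY$ is removable.

{\rm (b)} Let $E$ be a symplectic space of dimension $2n$ and $E'$ a
quadratic space of dimension $2n+1$, or let $E$ be a hermitian space
and $E'$ a skew-hermitian space of the same dimension $n$. Let $H$ be
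the product of the two isometry groups. Call $\phi\in\Hom(E,E')$
regular if $\phi^*\phi$ is invertible and has distinct eigenvalues.
Then the orbital integrals of regular elements span a weakly dense
subspace of the $H$-invariant distributions on $\Hom(E,E')$.
\end{introcorollary}

When $\bZ$ is empty, Theorem \ref{A} is the criterion of Gelfand and
Kazhdan \cite{GK75,BZ76}, and it needs no temperedness. Li, Sun and
Tian \cite{LST11} showed that every double coset in the Jacobi group of
an orthogonal-symplectic or unitary dual pair is stable under a
suitable $\sigma$. This gave the multiplicity one part of Howe duality
in every residue characteristic, and the remaining part was proved in
\cite{GT16}. In most other problems some double cosets are not stable.
They have been treated by arguments special to the pair at hand, as in
\cite{JR96,AGRS10,Su12,CS20} and recently in \cite{CSW26,Ge26,We26}.
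The closest general result that I know is the descent theorem of
Aizenbud and Gourevitch \cite{AG09}. It reduces the problem to Luna
slices, and leaves an analysis of the nilpotent cone of each slice. We
use the same slices, and Proposition \ref{linear} takes the place of
that analysis. When $\bX$ is a point, Corollary \ref{C}(a) amounts to
Harish-Chandra's density theorem \cite{HC99}. Rader and Rallis
\cite{RR96} found that its analog fails for some symmetric spaces.

The proof cuts an invariant domain in $V\oplus V^*$ into lattice
cosets, by a nearest point construction in the Bruhat--Tits building,
and quantizes each coset. The construction is in the spirit of Kempf's
optimal cocharacters \cite{Ke78}. The resulting operator is modelled on
the building formulas for depth projectors in \cite{MS10,BKV16}.

Archimedean fields and non-reductive $\bS$ are not treated. Dual pairs
whose members have very different split ranks are not tempered, so the
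theorem of \cite{LST11} is a special case of Theorem \ref{A} only for
some dual pairs.

\section{A geometric result}

In this section $\bH$ is connected and reductive. Let $\cB$ be its
enlarged Bruhat--Tits building, with an $H$-invariant CAT(0) metric $d$
(see \cite{Ti79}). The action of $H$ on $\cB$ is proper and cocompact.
Fix a special point $o\in\cB$ and let $K$ be its stabilizer, a compact
open subgroup of $H$. Let $W$ be a finite dimensional representation of
$\bH$, with any norm $\|\cdot\|$. A lattice is a compact open
$\cO$-submodule, and $\log^+:=\max(\log,0)$.

\begin{prp}\label{tiling}
There exist an $H$-invariant subset $\Omega\subset W$, $K$-stable
lattices $\Lambda^-\subset\Lambda^+$, a constant $c$, and a partition
of $\Omega$ into subsets $Q$, called tiles, with the following
properties. Each tile $Q$ is a coset of a lattice $\Lambda_Q$, and there
are elements $h_Q\in H$ such that
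\begin{itemize}
\item[(a)] $h_Q\Lambda^-\subset\Lambda_Q$ and $Q\subset h_Q\Lambda^+$;
\item[(b)] $d(o,h_Qo)\leq c\,(1+\log^+\|w\|)$ for every $w\in Q$;
\item[(c)] $\Lambda^-$ is contained in a single tile.
\end{itemize}
If $W=W_1\oplus W_2$ as a representation, then each of these lattices
may be taken to be the sum of a lattice in $W_1$ and a lattice in $W_2$.
\end{prp}

We record two consequences. By (a) and the disjointness of the tiles,
\begin{equation}\label{count}
   \#\{Q\mid h_Q\in hK\}\leq[\Lambda^+:\Lambda^-]\qquad(h\in H).
\end{equation}
Together with (b), this shows that a compact set meets only finitely
many tiles. Hence $\Omega$ is an open and closed neighborhood of $0$.
Secondly, all the sets in the proposition may be multiplied by a common
scalar, at the cost of changing $c$. So we may arrange either that
$\Lambda^-$ contains a given compact set, or that $\Lambda^+$ lies in a
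given neighborhood of $0$.

The rest of this section is the proof of Proposition \ref{tiling}. The
apartment $\cA$ of a maximal split torus $\bT$ is an affine space under
$X_*(\bT)\otimes\R$. Our convention is that $\lambda(\varpi)$
translates it by $\lambda$.

\begin{lem}\label{norms}
There are ultrametric norms $|\cdot|_x$ on $W$, indexed by $x\in\cB$,
such that $|hw|_{hx}=|w|_x$ for all $h\in H$, and such that the
following holds for every maximal split torus $\bT$. If $w=\sum_a w_a$
is the decomposition of $w$ into $\bT$-weight vectors, $x\in\cA$ and
$\nu\in X_*(\bT)\otimes\R$, then
\begin{equation}\label{weights}
   |w|_{x+\nu}=\max_a\; q^{\la a,\nu\ra}\,|w_a|_x .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $W$ is faithful, by adding a faithful representation
and restricting the norms afterwards. By \cite[Theorem 2.2.1]{La00},
there is an $H$-equivariant map from $\cB$ to the enlarged building of
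$\GL(W)$, which sends the apartment of each $\bT$ affinely into the
apartment of a maximal split torus containing $\bT$. The building of
$\GL(W)$ is the space of norms on $W$, and an apartment consists of the
norms for which a given basis is orthogonal. Here the basis consists of
$\bT$-weight vectors. Equivariance under $T$ determines the linear part
of the affine map, and (\ref{weights}) follows.
\end{proof}

If $W=W_1\oplus W_2$, we use the maximum of such norms on the two
summands. Any two points of $\cB$ lie in an apartment, and all
apartments are conjugate. Therefore $x\mapsto\log|w|_x$ is convex along
geodesics for $w\neq0$, and there is a constant $c_0$ with
\begin{equation}\label{lip}
   |w|_x\leq q^{c_0\,d(x,x')}\,|w|_{x'}\qquad(w\in W,\ x,x'\in\cB).
\end{equation}
Put
\[
   C_w:=\{x\in\cB\mid |w|_x\leq 1\},\qquad
   \Omega:=\{w\in W\mid C_w\neq\emptyset\}.
\]
The set $\Omega$ is $H$-invariant. For $w\in\Omega$ the set $C_w$ is
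closed and convex, so it has a unique point $x(w)$ nearest to $o$. For
$x\in\cB$, let $\Lambda_x$ be the lattice $\{u\in W\mid |u|_x<1\}$.

\begin{lem}\label{constant}
If $w\in\Omega$ and $u\in\Lambda_{x(w)}$, then $w+u\in\Omega$ and
$x(w+u)=x(w)$.
\end{lem}

\begin{proof}
By (\ref{lip}), $|u|_x<1$ for all $x$ near $x(w)$. Hence $C_{w+u}$ and
$C_w$ coincide near $x(w)$, and $x(w)$ is a local minimum of
$d(o,\cdot)$ on $C_{w+u}$. Both the function and the set are convex, so
it is a global minimum.
\end{proof}

The next lemma is a form of Hoffman's bound \cite{Ho52}.

\begin{lem}\label{hoffman}
There is a constant $c_1$ such that
$d(o,x(w))\leq c_1\log_q^+|w|_o$ for all $w\in\Omega$.
\end{lem}

\begin{proof}
Choose an apartment containing $o$ and $x(w)$, and take $o$ as its
origin. Identify weights with vectors by means of the metric. By
(\ref{weights}), $C_w$ meets the apartment in the polyhedron
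\[
   \{\nu\mid \la a,\nu\ra\leq-\log_q|w_a|_o
       \textrm{ for all $a$ with } w_a\neq 0\},
\]
and $\nu_0:=x(w)$ is the point of this polyhedron nearest to the
origin. Therefore $-\nu_0=\sum_a t_a\,a$ with $t_a\geq0$, where $a$
runs over weights whose inequality is an equality at $\nu_0$. By
Carath\'eodory's theorem we may take these weights to be linearly
independent. Up to conjugacy there are only finitely many sets of
weights, so $\sum_a t_a\leq c_1|\nu_0|$ for a constant $c_1$. Now
\[
   |\nu_0|^2=-\sum_a t_a\la a,\nu_0\ra=\sum_a t_a\log_q|w_a|_o
   \leq c_1|\nu_0|\,\log_q^+|w|_o . \qedhere
\]
\end{proof}

By Lemma \ref{constant}, the cosets $Q=w+\Lambda_{x(w)}$, $w\in\Omega$,
form a partition of $\Omega$, and $x(w)$ is constant on each of them.
Call its value $x_Q$. By cocompactness there are a constant $r$ and
elements $h_Q\in H$ with $d(h_Qo,x_Q)\leq r$. Put
\[
   \Lambda^-:=\{u\mid |u|_o<q^{-c_0r}\},\qquad
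   \Lambda^+:=\{u\mid |u|_o\leq q^{c_0r}\}.
\]
Then (a) follows from (\ref{lip}), and (b) follows from Lemma
\ref{hoffman}. The tile containing $0$ is $\Lambda_o$, which gives (c).
Proposition \ref{tiling} is proved.

\section{The linear case}

We begin with terminology for a general action. Call a test function
\emph{null} if every equivariant distribution kills it. Equivalently,
it is a linear combination of functions $h\cdot\varphi-\chi(h)\varphi$.
The product of a null function with an invariant locally constant
function is null. Let $D=(D_1,\dots,D_l)$ be a tuple of invariant
continuous $\rk$-valued functions, and put $|D|:=\max_i|D_i|$. Call $f$
\emph{negligible} if $f\cdot 1_{|D|>\epsilon}$ is null for every
$\epsilon>0$.

Now let $\bH$ be connected, and keep the notation $\cB,o,K$. Let $V$ be
a finite dimensional representation of $\bH$, with a fixed Haar
measure, and write $\Delta(\lambda):=\Delta(\lambda,0)$. Let $D$ be a
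tuple of $H$-invariant analytic functions on an $H$-invariant open
neighborhood $V'$ of $0$.

\begin{prp}\label{linear}
Assume that $\Delta(\lambda)\geq0$ for every cocharacter $\lambda$, and
that the germ of $D|_{V^\lambda}$ at $0$ is non-zero whenever
$\Delta(\lambda)=0$. Then $V'$ contains an $H$-invariant neighborhood
$V''$ of $0$, open and closed in $V$, such that every negligible
function supported in $V''$ is null.
\end{prp}

For a $K$-stable lattice $L\subset V$, a number $R>0$ and
$\varphi\in\Cc(V)$, put
\[
   I_{L,R}(\varphi):=\sum_{h\in H/K,\ d(o,ho)\leq R}
      |\chi(h)|\,|{\det}_V h|^{-1}\int_{hL}|\varphi(v)|\,dv .
\]
The proposition rests on two lemmas. The first one does not use the
assumptions on $\Delta$ and $D$.

\begin{lem}\label{operator}
Let $\xi$ be an equivariant distribution on $V$, let $f\in\Cc(V)$, and
let $M\subset V$ be a lattice. Then there are an equivariant
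distribution $\xi'$ with $\xi'(f)=\xi(f)$, a $K$-stable lattice $L$,
and constants $C,c$, such that
\[
   |\xi'(\varphi)|\leq C\,I_{L,cm}(\varphi)
\]
for all $m\geq1$ and all $\varphi$ which are supported in $M$ and
invariant under translation by $\varpi^mM$.
\end{lem}

\begin{lem}\label{volume}
Under the assumptions of Proposition \ref{linear}, there is a
$K$-stable lattice $M\subset V'$, on which $D$ is Lipschitz, with the
following property. Put
\[
   M_m:=\{v\in M\mid |D(v)|\leq q^{-m}\}.
\]
Then $\lim_{m\to\infty}I_{L,cm}(1_{M_m})=0$ for every $K$-stable
lattice $L$ and every $c>0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{linear}, assuming the two lemmas]
Take $M$ from Lemma \ref{volume}. Apply Proposition \ref{tiling} to
$W=V$, scaled so that $\Lambda^+\subset M$, and put $V'':=\Omega$. Then
$V''\subset HM$.

Let $f$ be negligible and supported in $V''$. Write
$f=\sum_i h_i\cdot\varphi_i$ with $\varphi_i$ supported in $M$. The
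function $\sum_i\chi(h_i)\varphi_i$ is negligible and differs from $f$
by a null function. So we may assume that $f$ is supported in $M$.

Put $f_m:=f\cdot1_{M_m}$. Then $f-f_m$ is null. Since $D$ is Lipschitz
on $M$, the function $f_m$ is invariant under $\varpi^{2m}M$ for large
$m$. Let $\xi$ be an equivariant distribution, and take $\xi'$ from
Lemma \ref{operator}. For large $m$,
\[
   |\xi(f)|=|\xi'(f)|=|\xi'(f_m)|\leq C\,\sup|f|\cdot I_{L,2cm}(1_{M_m}).
\]
The right hand side tends to $0$. Hence $\xi(f)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{operator}]
Fix a non-trivial character $\psi$ of $\rk$. Put
$\widehat\varphi(\eta):=\int_V\varphi(v)\psi(-\la\eta,v\ra)\,dv$ for
$\eta\in V^*$, and give $V^*$ the dual measure. The annihilator of a
lattice under $\psi(\la\cdot,\cdot\ra)$ is indicated by $\perp$.

Apply Proposition \ref{tiling} to $W=V\oplus V^*$, scaled so that
$\Lambda^-$ contains both $M\times M^\perp$ and
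$\supp f\times\supp\widehat f$. Write $\Lambda^+=L\times L^*$. A tile
has the form $Q=Q_1\times Q_2$, where $Q_1=v_0+M_1$ and
$Q_2=\eta_0+M_2$ for lattices $M_1\subset V$ and $M_2\subset V^*$. By
(a), $M_1\supset h_QM$ and $M_2\supset(h_QM)^\perp$. Therefore
\begin{equation}\label{planck}
   M_2^\perp\subset M_1 .
\end{equation}
Consider two operators on $\Cc(V)$: multiplication of $\varphi$ by
$1_{Q_1}$, and multiplication of $\widehat\varphi$ by $1_{Q_2}$. The
second is convolution with a function of $L^1$-norm one supported in
$M_2^\perp$. By (\ref{planck}) the two operators commute. Denote their
product by $P_Q$. It has the following properties.
\begin{itemize}
\item[(i)] $P_Q\varphi=0$ unless $Q$ meets
$\supp\varphi\times\supp\widehat\varphi$.
\item[(ii)] $P_Q\varphi$ is supported in $Q_1$, and its Fourier
transform is supported in $Q_2$.
\item[(iii)] $\|P_Q\varphi\|_{L^1}\leq\int_{Q_1}|\varphi|$.
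\end{itemize}

A compact set meets finitely many tiles. So by (i),
\[
   P\varphi:=\sum_Q P_Q\varphi
\]
is a finite sum, and $P$ maps $\Cc(V)$ to itself. Since the tiles
partition $\Omega$,
\[
   (P\varphi)(v)=\int_{V^*}1_\Omega(v,\eta)\,\widehat\varphi(\eta)\,
       \psi(\la\eta,v\ra)\,d\eta .
\]
The tiling is not $H$-invariant, but $\Omega$ is, and this formula
shows that $P$ commutes with $H$. By (c), the set
$\supp f\times\supp\widehat f$ lies in a single tile, so $Pf=f$. Thus
$\xi':=\xi\circ P$ is equivariant and $\xi'(f)=\xi(f)$.

It remains to estimate $\xi'$. By (ii) and (a), the function
$h_Q^{-1}\cdot P_Q\varphi$ is supported in $L$ and its Fourier
transform is supported in $L^*$. Such functions form a finite
dimensional space, on which $|\xi|\leq C_1\|\cdot\|_{L^1}$ for a
constant $C_1$. Using equivariance, (iii) and $Q_1\subset h_QL$, we get
\[
   |\xi(P_Q\varphi)|\leq C_1\,|\chi(h_Q)|\,|{\det}_V h_Q|^{-1}
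      \int_{h_QL}|\varphi| .
\]
For $\varphi$ as in the lemma, $\supp\varphi\times\supp\widehat\varphi$
lies in $M\times\varpi^{-m}M^\perp$. By (i) and (b), only tiles with
$d(o,h_Qo)\leq cm$ contribute to $P\varphi$, for a suitable constant
$c$. Summing over these tiles and using (\ref{count}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{volume}]
Fix a maximal split torus $\bT$ whose apartment contains $o$. Below,
$a$ runs over the weights of $\bT$ on $V$, counted with multiplicity.
The letter $C$ denotes constants independent of $m$ and of
$\lambda\in X_*(\bT)$.

\smallskip
\emph{Step 1: critical directions.} Cover $X_*(\bT)\otimes\R$ by
finitely many closed rational polyhedral cones, on each of which no
weight and no root takes both signs. The function $\Delta$ extends
linearly to each cone. Choose integral generators $\lambda_i$ of a
cone, and let $\mu$ be the sum of those $\lambda_i$ with
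$\Delta(\lambda_i)=0$ (an empty sum is $0$). Then $\Delta(\mu)=0$. If
$\la a,\mu\ra=0$, then $a$ vanishes on each of these generators,
because it does not change sign. The other generators have
$\Delta(\lambda_i)>0$. Writing $\lambda=\sum t_i\lambda_i$ with
$t_i\geq 0$, we find that
\begin{equation}\label{near}
   |\la a,\lambda\ra|\leq C\,\Delta(\lambda)\qquad
   \textrm{for $\lambda$ in the cone and all $a$ with }\la a,\mu\ra=0 .
\end{equation}
Only finitely many cocharacters $\mu$ arise, one for each cone.

\smallskip
\emph{Step 2: choice of $M$.} Choose a lattice $M^0\subset V'$ on which
every $D_i$ is given by a convergent power series. For each $\mu$ of
Step 1, the assumption on $D$ gives an index $i$ and a vector
$u_\mu\in V^\mu\cap M^0$ such that the series $t\mapsto D_i(tu_\mu)$ is
non-zero. Let $M\subset M^0$ be a $K$-stable lattice so small that, for
all $\mu$ and all $v\in M$, the series
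$D_i(v+tu_\mu)-D_i(tu_\mu)$ has smaller Gauss norm than $D_i(tu_\mu)$.
The Weierstrass preparation theorem then gives
\[
   |D_i(v+tu_\mu)|=\gamma\,|p_v(t)|\qquad(t\in\cO),
\]
where $p_v$ is a monic polynomial, and neither $\gamma>0$ nor
$\deg p_v$ depends on $v\in M$. If a monic polynomial of degree
$e\geq 1$ has absolute value at most $\epsilon$ at $t$, then $t$ is
within $\epsilon^{1/e}$ of a root. So there is $e\geq1$ such that
\begin{equation}\label{line}
   \vol\{t\in\cO\mid |D(v+tu_\mu)|\leq q^{-m}\}\leq C\,q^{-m/e}
\end{equation}
for all $\mu$, all $v\in M$ and all $m\geq 1$, where $\vol\cO=1$.

\smallskip
\emph{Step 3: reduction to the torus.} By the Cartan decomposition
(see \cite{Ti79} and \cite[I.1]{Wa03}), there is a finite set
$F\subset H$ centralizing $T$ such that the double cosets
$K\lambda(\varpi)^{-1}zK$, with $\lambda\in X_*(\bT)$ and $z\in F$,
cover $H$. Such a double coset contains at most
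$Cq^{\rho_\h(\lambda)}$ cosets $hK$, and $d(o,ho)=|\lambda|+O(1)$ on it.
Let $L'$ be a lattice which is the sum of its weight components and
contains $M$ and all $zL$, $z\in F$. Put
\[
   R_\lambda:=\lambda(\varpi)^{-1}L'\cap M .
\]
Since $M_m$ is $K$-stable,
\[
   I_{L,cm}(1_{M_m})\leq C\sum_{|\lambda|\leq Cm}
     q^{\rho_\h(\lambda)}\,|\chi(\lambda(\varpi))|^{-1}\,
     q^{-\sum_a\la a,\lambda\ra}\,\vol(R_\lambda\cap M_m).
\]
Moreover
\[
   \vol R_\lambda\leq\vol(\lambda(\varpi)^{-1}L'\cap L')
   =q^{\sum_a\min(\la a,\lambda\ra,0)}\vol L',
\]
and
$\sum_a\la a,\lambda\ra-\sum_a\min(\la a,\lambda\ra,0)=\rho_V(\lambda)$.
Therefore
\begin{equation}\label{sum}
   I_{L,cm}(1_{M_m})\leq C\sum_{|\lambda|\leq Cm}q^{-\Delta(\lambda)}\,
      \frac{\vol(R_\lambda\cap M_m)}{\vol R_\lambda}.
\end{equation}

\smallskip
\emph{Step 4: the estimate.} Given $\lambda$, let $\mu$ belong to a cone
containing it. The vector $u_\mu$ involves only weights $a$ with
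$\la a,\mu\ra=0$. By (\ref{near}), there is a constant $b\geq1$,
independent of $\lambda$, such that $\varpi^su_\mu\in R_\lambda$ for
some integer $s$ with $0\leq s\leq b\,(1+\Delta(\lambda))$. The lattice
$R_\lambda$ is then invariant under translation by $\varpi^s\cO u_\mu$.
Averaging over these translations and using (\ref{line}), we get
\[
   \frac{\vol(R_\lambda\cap M_m)}{\vol R_\lambda}
   \leq\min\bigl(1,\;Cq^{s-m/e}\bigr)
   \leq\bigl(Cq^{s-m/e}\bigr)^{1/b}
   \leq C\,q^{\Delta(\lambda)-m/(be)} .
\]
Thus every term of (\ref{sum}) is at most $Cq^{-m/(be)}$. The number of
terms is $O(m^{\dim\bT})$, and the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

We return to the notation of Theorem \ref{B}, and let $D$ be a tuple of
invariant regular functions with zero locus $\bZ$. We use two standard
facts, for which see \cite[Section 2.3]{AG09}. The $H$-orbit of
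$y\in Y$ is closed if and only if its $\bH$-orbit is Zariski closed. An
invariant open subset of $Y$ which contains all closed orbits is equal
to $Y$.

Let $y\in Y$ have a closed orbit. Its stabilizer $\bL$ is reductive.
Write $\mathfrak l$ for the Lie algebra of $\bL$, and put
$N:=T_yY/\h y$.

\begin{lem}\label{luna}
There are an $H$-invariant open and closed neighborhood $U$ of $y$ in
$Y$, an $L$-invariant open and closed neighborhood $N'$ of $0$ in $N$,
and an $H$-equivariant analytic isomorphism $H\times_LN'\cong U$ which
sends $(1,0)$ to $y$.
\end{lem}

\begin{proof}
Luna's theorem \cite{Lu73}, in the form over $\rk$ given in
\cite[Appendix A]{AG09}, provides a smooth affine $\bL$-stable locally
closed subvariety $\bX\ni y$ and strongly \'etale morphisms
$\bH\times_{\bL}\bX\to\bY$ and $\bX\to N$, the latter sending $y$ to
$0$. This means that they are the base changes of \'etale morphisms
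from $\bX\git\bL$ to $\bY\git\bH$ and to $N\git\bL$. Choose a compact
open neighborhood $B$ of the image of $y$ in $(\bX\git\bL)(\rk)$ which
both morphisms map homeomorphically onto compact open sets. The
preimage of $B$ in $X$ is then identified with an invariant open and
closed subset $N'$ of $N$. The preimage of $B$ in
$(\bH\times_{\bL}\bX)(\rk)$ is identified with an invariant open and
closed subset of $Y$. Let $U$ be the part of the latter which lies over
the open and closed orbit $H/L\subset(\bH/\bL)(\rk)$.
\end{proof}

\begin{lem}\label{local}
Assume that $\bZ$ is removable. Then $y$ has an invariant open and
closed neighborhood $U_y$ such that every negligible function supported
in $U_y$ is null.
\end{lem}

\begin{proof}
If $y\notin Z$, take $U_y:=\{|D|>\epsilon\}$ for a small $\epsilon$.
Assume that $y\in Z$. By Lemma \ref{luna} we view $N'$ as a subset of
$Y$, and $D$ as a tuple of $L$-invariant analytic functions on $N'$.

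We check the assumptions of Proposition \ref{linear} for the identity
component $\bL^\circ$ acting on $N$. Let $\lambda$ be a cocharacter of
$\bL$. As a representation of $\bL$, the space $T_yY$ is
$\h/\mathfrak l\oplus N$. Therefore
\[
   \rho_N(\lambda)-\rho_{\mathfrak l}(\lambda)
      +\log_q|\chi(\lambda(\varpi))|=\Delta(\lambda,y)\geq0 .
\]
Suppose that equality holds. Let $H^\lambda$ be the centralizer of
$\lambda$ in $H$. The action map
$H^\lambda\times(N^\lambda\cap N')\to Y^\lambda$ is submersive at
$(1,0)$. If $D$ vanished near $0$ in $N^\lambda$, it would vanish near
$y$ in $Y^\lambda$. Since $\bY^\lambda$ is smooth, $D$ would then vanish
on the whole component through $y$, contrary to (R2).

Proposition \ref{linear} now gives an $L^\circ$-invariant open and
closed neighborhood $N''\subset N'$ of $0$. Intersecting its finitely
many $L$-translates, we may assume that it is $L$-invariant. For
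$\varphi\in\Cc(N'')$, put
$\varphi^\sharp:=\sum_g\chi(g)^{-1}g\cdot\varphi$, where $g$ runs over
representatives of $L/L^\circ$. Then $\varphi$ is null for $L$ if and
only if $\varphi^\sharp$ is null for $L^\circ$, and the same holds with
``negligible'' in place of ``null''. Hence every function on $N''$ which
is negligible for $L$ is null for $L$.

Put $U_y:=H\times_LN''$. The groups $H$ and $L$ are unimodular. So
Frobenius descent \cite[1.5]{Be84} identifies the
$(H,\chi)$-coinvariants of $\Cc(U_y)$ with the $(L,\chi)$-coinvariants
of $\Cc(N'')$, compatibly with multiplication by invariant locally
constant functions. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We first show that every negligible $f\in\Cc(Y)$ is null. The sets
$U_y$ of Lemma \ref{local} cover $Y$, so finitely many of them,
$U_1,\dots,U_r$, cover the support of $f$. The product of $f$ with the
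characteristic function of
$U_i\setminus(U_1\cup\dots\cup U_{i-1})$ is negligible and supported in
$U_i$, hence null. The sum of these products is $f$.

Suppose that $f$ is killed by all equivariant distributions with
support disjoint from $Z$. Then it is killed by
$1_{|D|>\epsilon}\cdot\xi$ for every equivariant $\xi$. So $f$ is
negligible, and therefore null. This is the first assertion.

For the second, suppose that $f$ is killed by the equivariant measures
on all orbits in $Y\setminus Z$. Then so is $f\cdot1_{|D|>\epsilon}$.
Each fibre of $Y\setminus Z\to(\bY\git\bH)(\rk)$ is a finite union of
closed orbits, and an equivariant distribution on an orbit is a
measure. By the localization principle \cite[1.4]{Be84}, the
equivariant distributions supported on fibres span a weakly dense
subspace of the equivariant distributions on $Y\setminus Z$. Hence
$f\cdot1_{|D|>\epsilon}$ is null. Again $f$ is negligible, and
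therefore null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\bH:=\bS\times\bS$ act on $\bY:=\bJ$ by
$(s_1,s_2)j:=s_1js_2^{-1}$, and take $\chi=1$. A cocharacter
$\lambda=(\lambda_1,\lambda_2)$ fixes $j$ if and only if
$j\lambda_2j^{-1}=\lambda_1$. In that case
$\rho_{T_jJ}(\lambda)=\rho_{\mathfrak j}(\lambda_1)
=\rho_{\mathfrak j}(\lambda_2)$, so that
\[
   2\Delta(\lambda,j)=\delta(\lambda_1)+\delta(\lambda_2).
\]
This is non-negative, and it vanishes only when the component of
$\bJ^\lambda$ through $j$ is critical. Thus $\bZ$ is removable.

The involution $\sigma$ preserves every $H$-orbit in $J\setminus Z$. By
the theorem of Gelfand and Kazhdan \cite[Theorems 6.9 and 6.15]{BZ76},
applied as in \cite{LST11}, every $H$-invariant distribution on
$J\setminus Z$ is $\sigma$-invariant. So every $H$-invariant
distribution on $J$ with support disjoint from $Z$ is
$\sigma$-invariant. This is a weakly closed condition, and by Theorem
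\ref{B} it holds for all $H$-invariant distributions on $J$.

Since $J$ is unimodular, distributions and generalized functions on $J$
may be identified. The inequality in the theorem now follows from the
Gelfand--Kazhdan criterion, in the form stated in \cite{LST11}: it
holds for every irreducible admissible smooth $\pi$ as soon as every
bi-$S$-invariant generalized function on $J$ is invariant under a
continuous anti-automorphism.
\end{proof}

\section{Examples}

For real numbers $a_1,\dots,a_n$ and $b_1,\dots,b_n$, put
$A(t):=\#\{i\mid a_i>t\}$ and $B(t):=\#\{i\mid b_i>t\}$. Counting the
pairs separated by $t$ gives
\begin{equation}\label{square}
   \sum_{i,j}|a_i-b_j|-\sum_{i<j}|a_i-a_j|-\sum_{i<j}|b_i-b_j|
   =\int_\R(A(t)-B(t))^2\,dt .
\end{equation}
This vanishes exactly when the two multisets are equal.

\subsection{Proof of Corollary \ref{C}}
In (a), if $\lambda$ fixes $y=(g,x)$, then
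$\Delta(\lambda,y)=\rho_{T_xX}(\lambda)\geq0$. The weights of $\lambda$
on $T_xX$ have sum zero, because of the invariant top form. So equality
forces $\lambda$ to act trivially on $T_xX$, and hence on $\bX$. The
fixed locus is then $\bH^\lambda\times\bX$ or $\h^\lambda\times\bX$. It
is connected, and its $\bH$-translates are dense, since $\bH^\lambda$
contains a maximal torus. No non-zero invariant function vanishes on it.

In (b), the number $\Delta(\lambda,\phi)$ does not depend on $\phi$. In
the unitary case the action becomes, over an algebraic closure, that of
$\GL_n\times\GL_n$ on two copies of the $n\times n$ matrices, dual to
each other. So $\Delta$ is given by (\ref{square}), where $a_i$ and
$b_i$ are the weights of $\lambda$ in the two factors. In the other
case, let the weights on $E$ and $E'$ be $\pm a_i$ and $0,\pm b_i$,
with $a_i,b_i\geq0$. Then
\begin{align*}
   \Delta&=2\sum_{i,j}\max(a_i,b_j)-2\sum_{i<j}\max(a_i,a_j)
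       -2\sum_{i<j}\max(b_i,b_j)-\sum_i(a_i+b_i)\\
     &=\int_0^\infty(A(t)-B(t))^2\,dt .
\end{align*}
In both cases $\Delta\geq0$, and if $\Delta=0$ we may number the weights
so that $a_i=b_i$. With respect to standard bases of weight vectors
over an algebraic closure, $\lambda$ then fixes all diagonal maps
$\phi$, and a generic diagonal map is regular. So the non-regular
locus, which is cut out by invariant functions, is removable. By Witt's
theorem, the regular elements for which $\phi^*\phi$ has a given
characteristic polynomial form a single geometric orbit, which is
therefore closed. Now apply Theorem \ref{B}. \qed

\medskip

For the Jacobi group attached to a pair in (b), with $\bS$ the product
of the two isometry groups, $\delta$ is the function $\Delta$ just
computed. So for these pairs only the regular orbits are needed in the
argument of \cite{LST11}.

\subsection{Two illustrations of Theorem \ref{A}}
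The conclusions here are known. They show how little is left to check.

Let $\bJ=\GL_{n+1}\times\GL_n$, let $\bS=\GL_n$ be embedded diagonally,
and let $\sigma$ be the transpose. Then $\delta(\lambda)=\sum_i|a_i|$,
where $a_i$ are the weights of $\lambda$, so $\bJ$ is the only critical
subvariety. The double coset of $(g,h)$ is determined by the
$\GL_n(\rk)$-conjugacy class of
$gh^{-1}=\left[\begin{smallmatrix}x&v\\ \eta&z\end{smallmatrix}\right]$.
Take $D:=\det(\eta x^{i+j}v)_{0\leq i,j<n}$. Where $D\neq0$, this class
is determined by $z$, the characteristic polynomial of $x$ and the
numbers $\eta x^iv$, and $\sigma$ preserves all of them. Since
$\pi^\vee$ is the twist of $\pi$ by the inverse transpose
\cite{GK75}, the two factors in Theorem \ref{A} are equal. This gives
the multiplicity one theorem of \cite{AGRS10} for general linear groups.

Next let $\bJ=\GL_{2n}\times\Gm\times\Gm$, and embed
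$\bS=\GL_n\times\GL_n$ by
$(s,s')\mapsto(\mathrm{diag}(s,s'),\det s,\det s')$. Put
$\sigma(g,z,z'):=(g^t,z,z')$. Now $\delta$ is given by (\ref{square}).
Two cocharacters with $\delta=0$ which are conjugate in $J$ are
conjugate in $S$. So every critical subvariety has a two-sided
$S$-translate containing $(\GL_2\otimes1_n)\times\{(1,1)\}$. Write
$g_{11},g_{12},g_{21},g_{22}$ for the blocks of $g$. The bi-invariant
function
\[
   D:=(zz')^{-2}\det g_{11}\det g_{12}\det g_{21}\det g_{22}
\]
therefore vanishes on no critical subvariety. Where $D\neq0$, the
double coset of $g$ in $\GL_{2n}(\rk)$ is determined by the conjugacy
class of $g_{11}^{-1}g_{12}g_{22}^{-1}g_{21}$, and so it contains
$g^t$. If $g^t=\mathrm{diag}(s_1,s_1')\,g\,\mathrm{diag}(s_2,s_2')$,
then the diagonal blocks give $\det(s_1s_2)=\det(s_1's_2')=1$. Hence
$\sigma$ preserves the double coset in $J$. We obtain the uniqueness of
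linear periods of $\GL_{2n}(\rk)$ twisted by an arbitrary character.
This was proved in \cite{CS20} outside a set of exceptional characters,
and it is contained in \cite[Theorem C]{We26}.

\subsection{Both conditions are needed}\label{sharp}
Let $\bH=\SL_n$, $n\geq2$, act on $\rk^n\oplus(\rk^n)^*$. Take $\chi=1$,
and let $\bZ$ be the zero locus of the natural pairing $D$. Every
non-zero level set of $D$ is a single orbit, and its invariant measure
is $\GL_n(\rk)$-invariant. By the localization principle, every weak
limit of invariant distributions supported away from $Z$ is
$\GL_n(\rk)$-invariant. A Haar measure on $\rk^n\oplus0$ is invariant
under $\SL_n(\rk)$ but not under $\GL_n(\rk)$. So the conclusion of
Theorem \ref{B} fails. Here
\[
   \Delta=\sum_i|a_i|-\sum_{i<j}|a_i-a_j| .
\]
For $n=2$ this is identically zero, so (R1) holds and only (R2) fails.
For $n=3$ it is negative for every $\lambda\neq0$, so (R2) holds and
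only (R1) fails.

\end{document}
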